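\documentclass[11pt,a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{defi}{Definition}[section]
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{remark}[defi]{Remark}
\numberwithin{equation}{section}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}

\title{From the Landau equation to Leray solutions\\ by a relative entropy method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We derive the incompressible Navier--Stokes--Fourier system from the space-inhomogeneous Landau equation with Coulomb interactions, or any other soft potential, globally in time and for data of arbitrary size. The result covers all renormalized solutions with defect measure whose initial relative entropy is of the order of the squared Knudsen number. For well-prepared data the limit velocity is a Leray solution. The proof compares the entropy production with its linearization up to a tensorization defect, which is controlled by the Hellinger distance. The same estimates give the incompressible Euler limit, with a rate, for solutions that satisfy local conservation laws.
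\end{abstract}

\section{Introduction}

\subsection{Background and main results}

We study the Landau equation on the torus $\T^3$ of unit volume, with Knudsen number $\eps$ and Mach number $\delta$:
\begin{equation}\label{eq:landau}
\delta\,\partial_tf+v\cdot\nabla_xf=\frac1\eps\,\nabla_v\cdot J,\qquad J=\bar a\nabla_vf-\bar bf .
\end{equation}
The unknown is $f(t,x,v)\ge0$, with $v\in\R^3$. The coefficients $\bar a,\bar b,\bar c$ are the convolutions in velocity of $f$ with
$$a(z)=|z|^{\gamma+2}\Pi(z),\qquad b=\nabla\cdot a=-2|z|^\gamma z,\qquad c=\nabla\cdot b,$$
where $\Pi(z)$ is the orthogonal projection on $z^\perp$. We fix $\gamma\in[-3,0)$. Plasmas correspond to $\gamma=-3$, in which case $\bar c=-8\pi f$. We write $M=(2\pi)^{-3/2}e^{-|v|^2/2}$ and
$$H(f|g)=\int_{\R^3}\Big(f\ln\frac fg-f+g\Big)dv,\qquad \mathbf H(f|g)=\int_{\T^3}H(f|g)\,dx .$$

When $\delta=\eps\to0$, fluctuations of size $\eps$ around $M$ should obey the Navier--Stokes--Fourier system
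\begin{equation}\label{eq:nsf}
\partial_tu+\nabla_x\cdot(u\otimes u)+\nabla_xp=\nu\Delta_xu,\quad\nabla_x\cdot u=0,\quad
\partial_t\theta+\nabla_x\cdot(u\theta)=\kappa\Delta_x\theta .
\end{equation}
The coefficients are those of Chapman and Enskog. Let $A(v)=v\otimes v-\frac13|v|^2I$, $B(v)=\frac12(|v|^2-5)v$ and
$$\mathcal D(\psi)=\frac12\iint a(v-v_*):(\nabla\psi-\nabla\psi_*)^{\otimes2}MM_*\,dv\,dv_*,$$
where a star denotes evaluation at $v_*$. With suprema over nonzero $\psi\in C_c^\infty(\R^3)$,
\begin{equation}\label{eq:coef}
\nu=\sup_\psi\frac{(\int MA_{12}\psi)^2}{\mathcal D(\psi)},\qquad
\kappa=\frac25\sup_\psi\frac{(\int MB_1\psi)^2}{\mathcal D(\psi)}.
\end{equation}

For general data, the known global solutions of \eqref{eq:landau} are the renormalized solutions with defect measure (Definition \ref{def:sol}), and those of \eqref{eq:nsf} are Leray's. Our main result connects the two theories. We denote by $\mathbb P$ the Leray projector.

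\begin{theorem}\label{thm:ns}
Let $\gamma\in[-3,0)$ and $\delta=\eps$. Let $f^\eps$ be any renormalized solutions of \eqref{eq:landau} whose initial data satisfy:
\begin{itemize}
\item (Entropy bound) $\mathbf H(f_0^\eps|M)\le C_0\eps^2$ for some $C_0<\infty$.
\item (Initial moments) $\eps^{-1}\int(f_0^\eps-M)\,(1,v,\frac13|v|^2-1)\,dv\to(\rho_0,u_0,\theta_0)$ in $\mathcal D'(\T^3)$, with the normalization $\int(\rho_0+\theta_0)\,dx=0$.
\end{itemize}
Then every sequence $\eps\to0$ has a subsequence along which, for all $T>0$,
$$\frac{f^\eps-M}\eps\rightharpoonup M\Big(u\cdot v+\theta\,\frac{|v|^2-5}2\Big)\quad\text{weakly in }L^1\big((0,T)\times\T^3\times\R^3;(1+|v|^2)\,dt\,dx\,dv\big).$$
The pair $(u,\theta)\in C([0,\infty);L^2_{\rm weak})\cap L^2_{\rm loc}([0,\infty);H^1)$ is a weak solution of \eqref{eq:nsf} with initial data $(\mathbb Pu_0,\frac35\theta_0-\frac25\rho_0)$. For all $t\ge0$,
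\begin{equation}\label{eq:energy}
\frac12\int\Big(|u_t|^2+\frac52\theta_t^2\Big)dx+\int_0^t\!\!\int\Big(\nu|\nabla_xu|^2+\frac52\kappa|\nabla_x\theta|^2\Big)dx\,ds\le\limsup_{\eps\to0}\frac{\mathbf H(f_0^\eps|M)}{\eps^2}.
\end{equation}
Suppose moreover that the data are well prepared: $\nabla_x\cdot u_0=0$, $\rho_0+\theta_0=0$, and the right hand side of \eqref{eq:energy} equals $\frac12\int(|u_0|^2+\frac52\theta_0^2)$. Then $u$ is a Leray solution, that is, it also satisfies $\frac12\|u_t\|_{L^2}^2+\nu\int_0^t\|\nabla_xu\|_{L^2}^2\le\frac12\|u_0\|_{L^2}^2$.
\end{theorem}

\begin{remark}
There is no smallness condition on $C_0$, and no regularity or extra moment is assumed. Well-prepared data exist for every $(u_0,\theta_0)\in L^2$ with $\nabla_x\cdot u_0=0$, see \cite{BGL}. Subsequences appear because weak solutions of \eqref{eq:nsf} are not known to be unique.
\end{remark}

Our second result is a weak-strong estimate in the inviscid regime $\eps\ll\delta$. It requires one more property of the solution, introduced for the Boltzmann equation in \cite{LM01}: there is a measure $\mathfrak m_t$ on $\T^3$, with values in nonnegative symmetric matrices, such that
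\begin{equation}\label{eq:local}
\begin{gathered}
\delta\,\partial_t\!\int f\,dv+\nabla_x\cdot\!\int vf\,dv=0,\qquad
\delta\,\partial_t\!\int vf\,dv+\nabla_x\cdot\Big(\int v\otimes vf\,dv+\mathfrak m\Big)=0,\\
\iint|v|^2f_t+\int\tr\mathfrak m_t\le\iint|v|^2f_0\quad\text{for a.e. }t .
\end{gathered}
\end{equation}
This holds for any limit of approximations that conserve mass and momentum locally and energy globally, $\mathfrak m$ being the defect in the convergence of the second moments.

\begin{theorem}\label{thm:euler}
Let $\gamma\in[-3,0)$ and $\eps,\delta\in(0,1]$. Let $(u,p)\in C^1([0,T]\times\T^3)$ solve the incompressible Euler equations, and let $M^u=M(v-\delta u)$. Let $f$ be a renormalized solution of \eqref{eq:landau} of unit mass that satisfies \eqref{eq:local}. Then, for a.e. $t\in[0,T]$,
$$\frac{\mathbf H(f_t|M^u_t)}{\delta^2}\le C\Big(\frac{\mathbf H(f_0|M^u_0)}{\delta^2}+\frac\eps\delta+\delta^2\Big),$$
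where $C$ depends only on $\gamma$, $T$ and $\|(u,p)\|_{C^1}$.
\end{theorem}

When the right hand side tends to $0$, the weighted Pinsker inequality \cite{BV} gives $\delta^{-1}\int vf\,dv\to u$ in $L^\infty(0,T;L^1)$. We do not treat hard potentials, boundaries or self-consistent fields.

\subsection{Review of the literature and discussion}

\noindent\textbf{Fluid limits of weak solutions.} The derivation of Leray solutions from renormalized solutions of the Boltzmann equation was proposed by Bardos, Golse and Levermore \cite{BGL}. After progress in \cite{LM01,GL}, it was achieved by Golse and Saint-Raymond \cite{GSR04,GSR09}. It was extended to soft cutoff potentials by Levermore and Masmoudi \cite{LeM} and to non-cutoff kernels by Ars\'enio \cite{Ars}. The incompressible Euler limit is due to Saint-Raymond \cite{SR}, following \cite{LM01}. All these works concern the Boltzmann operator. The closest to Theorem \ref{thm:ns} is \cite{Ars}, where the solutions also carry a defect measure.

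\medskip\noindent\textbf{The Landau equation.} Here the Navier--Stokes limit has been obtained for strong solutions, by Guo \cite{Guo}, Rachid \cite{Rac}, Carrapatoso, Rachid and Tristani \cite{CRT}, and at lower regularity by Carrapatoso, Gallagher and Tristani \cite{CGT}. These results need Sobolev regularity, and they either assume small data or stop when the fluid solution ceases to be strong. They cannot be carried over to general data by a uniqueness argument. The recent weak-strong principle of Wang \cite{Wang} concerns uniformly continuous solutions, and renormalized solutions have been conjectured to be non-unique \cite{GGN}. We know of no earlier derivation of Leray solutions from the Landau equation.

\medskip\noindent\textbf{Relative entropy and the tensorization defect.} Our starting point is Tabary's weak-strong principle for the homogeneous equation \cite{Tab}. There the error in the evolution of $H(f|g)$ is a \emph{tensorization defect}, carried by $(f-g)\otimes(f-g)$. After integration by parts, such terms are bounded through the Hellinger distance. In particular, the relative entropy production controls a relative Fisher information up to the relative entropy.

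The constants in \cite{Tab} depend on moments and on the entropy of $f$, for which we have no bound pointwise in $x$. We prove two versions of this mechanism around $M$ with universal constants. Lemma \ref{lem:fisher} bounds a truncated relative Fisher information. It controls the term quadratic in $\nabla_vf$ that renormalization creates, and it tolerates the Dirac mass in the Coulomb coefficient $c$. Identity \eqref{eq:defect} isolates the tensorization defect, which in the limit contributes to the convection terms of \eqref{eq:nsf}.

\medskip\noindent\textbf{Other ingredients.} We follow the architecture of \cite{GSR09}: square-root fluctuations, a relaxation estimate, truncated conservation laws and uniform integrability. The removal of the defect measure through global conservation laws follows \cite{Ars}. Lemma \ref{lem:relax} adapts an argument of Desvillettes and Villani \cite{DV}, developed in \cite{Des,CDH}. Acoustic waves are handled as by Lions and Masmoudi \cite{LM99}, and the proof of Theorem \ref{thm:euler} follows the scheme of \cite{LM01,SR}. For uniform integrability we do not use the $L^1$ theory of \cite{GSR04,ASR}. Instead, Lemma \ref{lem:average} obtains a Sobolev bound from the $L^2$ averaging method \cite{GLPS,DL}, by pairing errors of size $\eps$ in $L^1$ with a bound of size $1/\eps$ in $L^\infty$.

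\subsection{Definitions and notation}

Let $\sigma=|v-v_*|^{1+\gamma/2}\Pi(v-v_*)$, so that $\sigma^2=a(v-v_*)$. For $F=\sqrt f\in H^1_{\rm loc}(\R^3)$, the entropy production is
$$D(f)=2\iint|q|^2dv\,dv_*,\qquad q=\sigma\,(F_*\nabla F-F\nabla F_*).$$
We set $D(f)=+\infty$ otherwise. For $f$ of finite mass, energy and entropy this agrees with the distributional definition, because finiteness of the latter implies $\jap v^{\gamma/2}\nabla F\in L^2$ by \cite{Des}. Here $\jap v=(1+|v|^2)^{1/2}$.

\begin{defi}\label{def:sol}
Let $f_0\ge0$ have finite mass, energy and entropy. A \emph{renormalized solution} (with defect measure) of \eqref{eq:landau} is a nonnegative $f\in C([0,\infty);L^1_{\rm weak}(\T^3\times\R^3))$, equal to $f_0$ at $t=0$, with the following two properties. First, for all $t$,
$$\iint f_t=\iint f_0,\quad\iint|v|^2f_t\le\iint|v|^2f_0,\quad
\iint f_t\ln f_t+\frac1{\eps\delta}\int_0^t\!\!\int D(f)\le\iint f_0\ln f_0 .$$
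Second, for every smooth concave $\beta$ on $[0,\infty)$ with $\beta(0)=0$ and $\beta'$ compactly supported, $\beta''(f)\,\bar a\nabla_vf\cdot\nabla_vf$ is locally integrable and, in distributions,
\begin{multline}\label{eq:renorm}
\eps(\delta\partial_t+v\cdot\nabla_x)\beta(f)\ge\nabla_v^2:(\bar a\beta(f))-2\nabla_v\cdot(\bar b\beta(f))\\
+\bar c\,\big(\beta(f)-f\beta'(f)\big)-\beta''(f)\,\bar a\nabla_vf\cdot\nabla_vf .
\end{multline}
\end{defi}

\begin{remark}
This formulation comes from Lions \cite{Lions}. Global solutions are constructed by Villani \cite{Vil} and Alexandre and Villani \cite{AV}, by arguments that apply equally on the torus. The entropy inequality is inherited from the approximations, which converge strongly in $L^1$, by lower semicontinuity of $D$. If \eqref{eq:renorm} is stated for strictly concave functions, ours are reached by adding $\eta y/(1+y)$ and letting $\eta\to0$. We use nothing about the solutions beyond Definition \ref{def:sol} and, in Theorem \ref{thm:euler}, \eqref{eq:local}.
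\end{remark}

Unmarked gradients are in $v$, and $\|\cdot\|$ is the norm of $L^2(\R^3_v)$. We let $m=\sqrt M$, and $P$ is the orthogonal projection on $m\cdot\mathrm{span}\{1,v_1,v_2,v_3,|v|^2\}$. The centered ball of radius $L$ is $\mathcal B_L$. We fix a smooth radial $\zeta$ with $\one_{\mathcal B_1}\le\zeta\le\one_{\mathcal B_2}$ and put $\zeta_R=\zeta(\cdot/R)$. Finally,
$$\|r\|_-=\|\jap v^{\gamma/2-1}r\|,\qquad\|\psi\|_{\mathcal V}^2=\|m\psi\|_-^2+\|m\nabla\psi\|_-^2,$$
and $\mathcal V$ is the corresponding Hilbert space.

Section \ref{sec:est} contains the estimates in velocity. Theorems \ref{thm:ns} and \ref{thm:euler} are proved in Sections \ref{sec:ns} and \ref{sec:euler}. Two auxiliary arguments are given in the appendices.

\section{The relative entropy estimates}\label{sec:est}

\subsection{Setup}

In this section $f=f(v)\ge0$ is any function with $H=H(f|M)<\infty$ and $D=D(f)<\infty$. No constant depends on $f$. We write
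$$w=F-m,\qquad Z=f/M,\qquad\mathfrak h=f\ln Z-f+M,\qquad|q|_*(v)=\|q(v,\cdot)\|.$$
We have $\mathfrak h\ge w^2$, so that $\|w\|^2\le H$. We also have $\mathfrak h\ge\frac12f\ln Z$ when $\ln Z\ge2$. Comparing $\ln Z$ with $2+|v|^2/32$ gives the second of the bounds
\begin{equation}\label{eq:h}
f\one_{Z\ge2}\le C\mathfrak h,\qquad\jap v^2f\le C(\mathfrak h+M^{7/8}).
\end{equation}

Since $F\in H^1_{\rm loc}$, we have $f\in L^3_{\rm loc}$. Hence $\bar a\in L^\infty_{\rm loc}$ and $\bar b,\bar c\in L^3_{\rm loc}$, which justifies the integrations by parts in $v$ below. An integration by parts in $v_*$, with a cutoff that disappears because $f$ has finite energy, gives
\begin{equation}\label{eq:J}
J=2F\int F_*\,\sigma q\,dv_*,\qquad\text{hence}\qquad|\xi\cdot J|\le2F\,(\bar a\xi\cdot\xi)^{1/2}|q|_*\quad(\xi\in\R^3).
\end{equation}
Let $\alpha=(\gamma+2)_+<2$, and let $\mathcal K$ be the locally finite measure $(|z|^{\gamma+2}+|z|^{\gamma+1})dz+|c|$. Then
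\begin{equation}\label{eq:K}
\mathcal K*M^{1/4}\le C\jap v^\alpha,\qquad\int M^{1/4}|\varphi|\;\mathcal K*(M^{1/4}|\psi|)\le C\|\varphi\|\|\psi\| .
\end{equation}
The second bound follows from the first by the Cauchy--Schwarz inequality.

Define $\ell\psi=mm_*\sigma(\nabla\psi-\nabla\psi_*)$, so that $\mathcal D(\psi)=\frac12\|\ell\psi\|_{L^2}^2$. Because $\sigma$ annihilates $v-v_*$, expanding $F=m+w$ yields
\begin{equation}\label{eq:defect}
q=\ell(w/m)+\sigma(\nabla-\nabla_*)(ww_*).
\end{equation}
The last term is the tensorization defect. It is a derivative of a function whose norm in $L^2(\R^6)$ is $\|w\|^2\le H$.

\subsection{Relaxation towards local equilibrium}

\begin{lemma}\label{lem:relax}
We have $\|w-Pw\|_-\le C(\sqrt D+\|w\|^2)$. There is $c_0>0$ such that, if $\|w\|\le c_0$, the same bound holds for $\|(w-Pw)/m\|_{\mathcal V}$.
\end{lemma}

\begin{proof}
The first claim is trivial when $\|w\|>c_0$, so we prove the second. Let $X=\sqrt D+\|w\|^2$, $z=v-v_*$, and
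$$W=\nabla F+\tfrac v2F=\nabla w+\tfrac v2w=m\nabla(w/m).$$
Then $q=\sigma(F_*W-FW_*)$, so that
\begin{equation}\label{eq:cross}
|z\times(F_*W-FW_*)|=|z|^{-\gamma/2}|q| .
\end{equation}
For $c_0$ small, the matrix $\int\zeta F\,(1,v)^{\otimes2}$ has a bounded inverse. We can therefore find functions $\psi_j$, each equal to $\zeta$ times an affine function with bounded coefficients, such that $\int\psi_jF=0$ and $\int v\psi_jF=-e_j$. Integrating the cross product in \eqref{eq:cross} against $\psi_j(v_*)$, we get
$$e_j\times W(v)=F(v)\int\psi_j(v_*)\,(v-v_*)\times W_*\,dv_*+O\big(\jap v^{-\gamma/2}|q|_*\big).$$
The integral is affine in $v$. Its coefficients are $O(\|w\|)$, by an integration by parts. Since $\sum_je_j\times(e_j\times W)=-2W$, there are a matrix $S$ and a vector $s$ such that
$$W=F\,(Sv+s)+E,\qquad|S|+|s|\le C\|w\|,\qquad\|\jap v^{\gamma/2}E\|\le C\sqrt D .$$

With this expression, the cross product equals $FF_*\,z\times Sz+z\times(F_*E-FE_*)$. Therefore
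$$\|mm_*\,z\times Sz\|_{L^2(\mathcal B_1\times\mathcal B_1)}\le C\sqrt D+C\|w\||S|\le CX .$$
The left hand side is a seminorm in $S$ that vanishes only on multiples of $I$. Thus $|S-\lambda I|\le CX$ for some $\lambda\in\R$. With $\chi=\frac\lambda2|v|^2+s\cdot v$,
$$\|m\nabla(w/m-\chi)\|_-=\|E+w\,(Sv+s)+m(S-\lambda I)v\|_-\le CX .$$
The measure $M\jap v^{\gamma-2}dv$ satisfies a Poincar\'e inequality, because its potential is a bounded perturbation of a uniformly convex function. After adding a constant to $\chi$, we get $\|w/m-\chi\|_{\mathcal V}\le CX$. To conclude, note that $\psi\mapsto\psi-P(m\psi)/m$ is bounded on $\mathcal V$ and vanishes on $\chi$.
\end{proof}

We next estimate the region where $f$ is large compared with $M$. Define
$$Y=D^{3/4}+\|w\|^2\min(1,\|w\|),\qquad N=\int\big(\jap v^\alpha f+M^{7/8}\big)\one_{Z\ge2}\,dv .$$

\begin{lemma}\label{lem:tails}
For every $\eta>0$,
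\begin{gather}
\int M^{7/8}\one_{Z\ge2}+\int\jap v^4|w\one_{Z<2}-Pw|^2\le CY,\label{eq:t1}\\
\int\jap v^2w^2\le C(H+Y),\qquad N\le\eta H+C_\eta Y.\label{eq:t2}
\end{gather}
\end{lemma}

\begin{proof}
We have $|w|\le m$ on $\{Z<2\}$, which gives \eqref{eq:t1} when $\|w\|\ge1$. Assume $\|w\|\le1$. Write $Pw=m\chi$ and $r=w-Pw$, so that $|\chi|\le C\|w\|\jap v^2$. H\"older's inequality and Lemma \ref{lem:relax} give
$$\int M^{1/8}|r|^{3/2}\le C\|r\|_-^{3/2}\le CY .$$
On $\{Z\ge2\}$ we have $r/m+\chi\ge\sqrt2-1$. Hence, on this set,
$$\jap v^4|Pw|^2\le CM^{7/8}\le C\big(M^{1/8}|r|^{3/2}+M^{7/8}|\chi|^3\big).$$
On $\{Z<2\}$ we have $|r|\le Cm\jap v^2$, hence $\jap v^4r^2\le CM^{1/8}|r|^{3/2}$. This proves \eqref{eq:t1}.

The first bound in \eqref{eq:t2} follows from \eqref{eq:t1} and \eqref{eq:h}, since $w^2\le f$ on $\{Z\ge2\}$. For the second, let $L\ge2$. Where $\ln Z\ge L\jap v^\alpha$, we have $\jap v^\alpha f\le2\mathfrak h/L$. Elsewhere $\jap v^\alpha f\le C_LM^{7/8}$, because $\alpha<2$.
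\end{proof}

\subsection{Control of the truncated Fisher information}

The next lemma is a renormalized form of the coercivity estimate of \cite[Section 2.4]{Tab}. We keep the true matrix $\bar a$ on the left hand side, since this is the quantity that appears in \eqref{eq:renorm}.

\begin{lemma}\label{lem:fisher}
Let $0\le\lambda\in C_c([0,\infty))$ and $\Theta(y)=\int_1^ys\lambda(s)\,ds$. For every $0\le\varphi\in C_c^1(\R^3)$,
$$\int\varphi\,\lambda(Z)M\,\bar a\nabla Z\cdot\nabla Z\le C_\lambda\|\varphi\|_\infty D+C\int(\varphi+|\nabla\varphi|)\jap v^2M|\Theta(Z)|\;\mathcal K*|f-M| .$$
\end{lemma}

\begin{proof}
Call $\mathcal I$ the left hand side. It is finite because $\sqrt Z\in H^1_{\rm loc}$. We have $J=M\bar a\nabla Z-MZV$ with $V=\bar b+\bar av$. Consequently
$$\mathcal I=\int\varphi\,\lambda(Z)\nabla Z\cdot J-\int\Theta(Z)\,\nabla\cdot(\varphi MV).$$
By \eqref{eq:J} and the boundedness of $Z\lambda(Z)$, the first term is at most $C_\lambda(\mathcal I\|\varphi\|_\infty D)^{1/2}$, and we absorb it. The field $V$ is linear in $f$ and vanishes for $f=M$, so it can be computed with $f-M$ in place of $f$. Since $\nabla\cdot V=\bar c+\bar b\cdot v+\tr\bar a$, we get $|V|+|\nabla\cdot V|\le C\jap v\,\mathcal K*|f-M|$. The claim follows.
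\end{proof}

We now fix the truncation. Let $\beta_1$ be smooth and concave, equal to $y$ on $[0,1]$ and constant on $[\frac43,\infty)$. Let $\omega\in C_c^\infty((2,3))$ be a probability density. We put
\begin{equation}\label{eq:beta}
\beta_k(y)=k\beta_1(y/k),\qquad\beta(y)=\int\beta_k(y)\,\omega(k)\,dk .
\end{equation}
Then $\beta$ is smooth and concave, $\beta(y)=y$ on $[0,2]$, and $\beta$ is constant on $[4,\infty)$. Let $\Gamma=|\cdot|^{\gamma+2}*(f\one_{Z\ge2})$. From $f\le2M+f\one_{Z\ge2}$, \eqref{eq:J} and \eqref{eq:K} we obtain
\begin{equation}\label{eq:U}
|\beta'(Z)J|\le Cm\big(\jap v+\sqrt\Gamma\big)|q|_*,\qquad\int\jap v^4M\,\Gamma\le CN .
\end{equation}

\begin{lemma}\label{lem:errors}
Let $R,L\ge1$ and $\phi\in\{1,v_1,v_2,v_3,|v|^2\}$. Then
\begin{align}
\int\jap v^2\zeta_R\,|\beta''(Z)\nabla Z\cdot J|&\le C\big(R^2D+\sqrt{ND}\big),\label{eq:e1}\\
\Big|\int\beta'(Z)J\cdot\nabla(\phi\zeta_R)\Big|&\le C\sqrt D\,\big(\sqrt N+e^{-R^2/8}\big).\label{eq:e2}
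\end{align}
If $\int\zeta M\beta(Z)\ge\frac12\int\zeta M$, we also have
\begin{equation}\label{eq:e3}
\|M(\beta(Z)-1)\|_{H^1(\mathcal B_L)}^2\le C_L\Big(D+\int\jap v^2w^2\Big).
\end{equation}
\end{lemma}

\begin{proof}
\textit{Step 1.} Apply Lemma \ref{lem:fisher} with $\lambda=|\beta''|$ and $\varphi=\jap v^4\zeta_R$. Here $|\Theta(Z)|\le C\one_{Z\ge2}$. Since $|f-M|\le M+f\one_{Z\ge2}$, \eqref{eq:K} gives $\mathcal I\le C(R^4D+N)$. By \eqref{eq:J}, the left hand side of \eqref{eq:e1} is at most $C\sqrt{\mathcal ID}$. This proves \eqref{eq:e1}.

\textit{Step 2.} By \eqref{eq:U}, removing $\zeta_R$ in \eqref{eq:e2} costs no more than the right hand side. The field $q$ is odd under the exchange of $v$ and $v_*$, and $\sigma\nabla\phi=\sigma\nabla\phi_*$. Hence
$$\int\beta'(Z)J\cdot\nabla\phi=\iint FF_*\big(\beta'(Z)-\beta'(Z_*)\big)\,q\cdot\sigma\nabla\phi .$$
The integrand is symmetric, so it suffices to consider $Z\le Z_*$. It then vanishes unless $Z\le4$ and $Z_*\ge2$. The integral is thus bounded by $C\sqrt D\,(\int\jap v^2M\Gamma)^{1/2}\le C\sqrt{DN}$.

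\textit{Step 3.} The function $\zeta M\beta(Z)$ is smaller than $f$, bounded, supported in $\mathcal B_2$, and has mass bounded below. So there is a universal $r_0>0$ such that half of its mass lies at distance at least $r_0$ from any given line. For $|\xi|=1$ we have $a(v-v_*)\xi\cdot\xi=|v-v_*|^\gamma\,\mathrm{dist}(v_*,v+\R\xi)^2$. Hence $\bar a\ge c_LI$ on $\mathcal B_L$.

Apply Lemma \ref{lem:fisher} with $\lambda=1$ on $[0,4]$ and $\varphi=\zeta_L$. Now $M|\Theta(Z)|\le C\min(M,m|w|)$ and $|f-M|\le2m|w|+w^2$. By \eqref{eq:K}, $\mathcal I\le C(D+\int\jap v^2w^2)$. This bounds $\nabla\beta(Z)$ in $L^2(\mathcal B_L)$. Together with $M|\beta(Z)-1|\le Cm|w|$, it gives \eqref{eq:e3}.
\end{proof}

\section{The Navier--Stokes limit}\label{sec:ns}

We work in the setting of Theorem \ref{thm:ns}, on $\Omega=(0,T)\times\T^3$ for an arbitrary $T$. A diagonal extraction then covers all times. Constants may depend on $T$ and $C_0$, and we usually omit the index $\eps$. Section \ref{sec:est} applies to $f(t,x,\cdot)$ for a.e. $(t,x)$. We set
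$$g=\frac w\eps,\quad h=\frac H{\eps^2},\quad d=\frac D{\eps^4},\quad n=\frac N{\eps^2},\quad y=\frac Y{\eps^2}=\eps d^{3/4}+\|g\|^2\min(1,\eps\|g\|),$$
and $\Lambda=1+h+d$. Definition \ref{def:sol} gives, for all $t$,
\begin{equation}\label{eq:apriori}
\int h_t\,dx+\int_0^t\!\!\int d\,dx\,ds\le\eps^{-2}\mathbf H(f_0|M)\le C_0 .
\end{equation}
Thus $\Lambda$ is bounded in $L^1(\Omega)$. Lemma \ref{lem:tails} gives
\begin{equation}\label{eq:Lambda}
y+n+\|\jap vg\|^2\le C\Lambda .
\end{equation}

\subsection{Approximate conservation laws}

The truncated fluctuation $G=\eps^{-1}M(\beta(Z)-1)$ satisfies $|G|\le C\min(M/\eps,m|g|)$. We check in Appendix \ref{app:renorm} that \eqref{eq:renorm} implies
\begin{equation}\label{eq:G}
(\eps\partial_t+v\cdot\nabla_x)G=\nabla\cdot U+\eps\mu,\qquad U=\frac{\beta'(Z)J}{\eps^2},\qquad\mu=-\frac{\beta''(Z)\nabla Z\cdot J}{\eps^3}+\mu^+,
\end{equation}
where $\mu^+$ is a nonnegative Radon measure. Let $R=|\ln\eps|$ and
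$$(\rho_\eps,u_\eps,\theta_\eps)=\int\big(1,v,\tfrac13|v|^2-1\big)G\zeta_R\,dv,\qquad(\mathsf A_\eps,\mathsf B_\eps)=\frac1\eps\int(A,B)\,G\zeta_R\,dv .$$
The fields $\rho_\eps,u_\eps,\theta_\eps$ are bounded in $L^\infty_tL^2_x$. We use the first bound of \eqref{eq:h} for $|v|\le R$ and the second for $|v|>R$. This yields
\begin{equation}\label{eq:close}
\sup_t\iint\jap v^2\Big(\Big|G\zeta_R-\frac{f-M}\eps\Big|+(1-\zeta_R)\frac{|f-M|}\eps\Big)\le C\eps R^2+\frac C\eps e^{-R^2/4}\to0 .
\end{equation}

\begin{lemma}\label{lem:cons}
Let $e_\eps=(\int_\Omega n)^{1/2}$, which is bounded. Then $\int_{\Omega\times\R^3}\jap v^2\zeta_R\,d|\mu|\le Ce_\eps+o(1)$. The three distributions
\begin{equation}\label{eq:cons}
\begin{gathered}
\partial_t\rho_\eps+\frac1\eps\nabla_x\cdot u_\eps,\qquad
\partial_tu_\eps+\frac1\eps\nabla_x(\rho_\eps+\theta_\eps)+\nabla_x\cdot\mathsf A_\eps,\\
\frac32\partial_t\theta_\eps+\frac1\eps\nabla_x\cdot u_\eps+\nabla_x\cdot\mathsf B_\eps
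\end{gathered}
\end{equation}
are measures on $\Omega$ of total variation at most $Ce_\eps+o(1)$.
\end{lemma}

\begin{proof}
For $\phi$ as in Lemma \ref{lem:errors}, the bounds \eqref{eq:e1} and \eqref{eq:e2} read
$$\frac1{\eps^3}\int\jap v^2\zeta_R|\beta''(Z)\nabla Z\cdot J|\,dv+\frac1\eps\Big|\int U\cdot\nabla(\phi\zeta_R)\,dv\Big|\le C\sqrt{nd}+o(1)\Lambda .$$
The integral of the right hand side over $\Omega$ is at most $Ce_\eps+o(1)$. It remains to bound $\mu^+$. Test \eqref{eq:G} against $\jap v^2\zeta_R/\eps$. For a.e. $0<t_1<t_2<T$,
$$\int_{t_1<t<t_2}\jap v^2\zeta_R\,d\mu^+\le\Big[\iint\jap v^2\zeta_RG\Big]_{t_1}^{t_2}+Ce_\eps+o(1).$$
By \eqref{eq:close}, the quantity in brackets is uniformly within $o(1)$ of $I(t)=\eps^{-1}\iint\jap v^2\zeta_R(f_t-M)$. The function $I$ is continuous. By \eqref{eq:close}, mass conservation and the energy inequality, $I(t)\le I(0)+o(1)$. Letting $t_1\to0$ and $t_2\to T$ bounds $\mu^+$. To obtain the claim on \eqref{eq:cons}, test \eqref{eq:G} against $\zeta_R/\eps$ times $1$, $v$ and $\frac12(|v|^2-3)$.
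\end{proof}

In particular, each Fourier coefficient in $x$ of $(\rho_\eps,u_\eps,\theta_\eps)$ has bounded variation in time. By \eqref{eq:close} and the weak continuity of $f$, its right limit at $t=0$ converges to the corresponding coefficient of $(\rho_0,u_0,\theta_0)$.

\subsection{Compactness of the fluctuations}

To show that $e_\eps\to0$, we must exclude concentration of $\|g\|^2$ in $(t,x)$. We begin with velocity averages.

\begin{lemma}\label{lem:average}
For $\varphi\in C_c^\infty(\R^3)$, the average $\varrho=\int G\varphi\,dv$ is bounded in $L^2(0,T;H^{1/10})$ as $\eps\to0$. It is also bounded in $L^{p_0}(\Omega)$ for some $p_0>2$.
\end{lemma}

\begin{proof}
We use the preceding estimates on $(0,T+1)$. By \eqref{eq:U}, $U=U_2+\eps U_1$, with $U_i$ bounded in $L^i(dt\,dx\,dv)$. By Lemma \ref{lem:cons}, $\mu$ is a bounded measure over the support of $\varphi$. For a distribution $S$, let $S^s(t,x,v)=S(t+\eps s,x+sv,v)$. For $0<\tau\le1$, equation \eqref{eq:G} gives, on $\Omega$,
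$$\varrho=\frac1\tau\int_0^\tau\!\!\int G^s\varphi\,dv\,ds-\int_0^\tau\Big(1-\frac s\tau\Big)\int(\nabla\cdot U+\eps\mu)^s\varphi\,dv\,ds=:\varrho'+\varrho''.$$
Let $\Delta_j$, $j\geq0$, be a smooth Littlewood--Paley projection on spatial frequencies $|k|\sim2^j$.

To estimate $\varrho'$, extend $G$ by zero outside $(0,T+1)$ and take the Fourier transform in $(t,x)$, with dual variables $(k_0,k)$. The average in $s$ is a multiplier bounded by $\min(1,2/(\tau|\eps k_0+k\cdot v|))$. Its norm in $L^2(\mathrm{supp}\,\varphi)$ is at most $C(\tau|k|)^{-1/2}$. Since $G$ is bounded in $L^2$,
$$\|\Delta_j\varrho'\|_{L^2(\Omega)}\le C(\tau2^j)^{-1/2}.$$
For $\varrho''$ we use
$$\int(\nabla\cdot U)^s\varphi\,dv=-\int U^s\cdot\nabla\varphi\,dv-s\,\nabla_x\cdot\int U^s\varphi\,dv .$$
Hence $\Delta_j\varrho''$ is the sum of a term of size $C(\tau+\tau^22^j)$ in $L^2$ and a term of size $C\eps(\tau+\tau^22^j)$ in total variation. The latter is a function, since all the other terms are.

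Choose $\tau=2^{-3j/4}$. We obtain $\Delta_j\varrho=r_2+r_1$, with $\|r_2\|_{L^2}\le C2^{-j/8}$ and $\|r_1\|_{L^1}\le C\eps2^{-j/2}$. Since $\|\Delta_j\varrho\|_{L^\infty}\le C/\eps$,
$$\|\Delta_j\varrho\|_{L^2}^2=\int_\Omega(r_2+r_1)\,\Delta_j\varrho\le C2^{-j/8}\|\Delta_j\varrho\|_{L^2}+C2^{-j/2}.$$
Thus $\|\Delta_j\varrho\|_{L^2}\le C2^{-j/8}$, which is the first claim. The second follows from the Sobolev embedding and interpolation with $L^\infty_tL^2_x$.
\end{proof}

\begin{prop}\label{prop:ui}
The family $\|g\|^2$ is uniformly integrable on $\Omega$. Moreover, $y$, $n$ and $\|g-Pg\|^2$ tend to $0$ in $L^1(\Omega)$.
\end{prop}

\begin{proof}
Let $K\ge e^2$ and $L\ge1$. Treat separately the set $\{|v|>L\}$, the set $\{Z>K\}$, and the rest. By \eqref{eq:Lambda},
$$\|g\|^2\le\Big(\frac C{L^2}+\frac2{\ln K}\Big)\Lambda+C_{K,L}\|G\|_{L^2(\mathcal B_L)}^2 .$$
By Rellich's theorem, for each $\eta'>0$ there are finitely many $\varphi_i\in C_c^\infty(\mathcal B_L)$, independent of $G$, such that
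$$\|G\|_{L^2(\mathcal B_L)}^2\le\eta'\|G\|_{H^1(\mathcal B_L)}^2+\sum_i\Big(\int G\varphi_i\Big)^2 .$$
At points $(t,x)$ where the hypothesis of \eqref{eq:e3} holds, $\|G\|_{H^1(\mathcal B_L)}^2\le C_L\Lambda$. At the other points, $\|G\|\le C/\eps\le C|\int G\zeta|$. We add $\zeta$ to the $\varphi_i$, and choose first $K$ and $L$, then $\eta'$. For every $\eta>0$ this gives
$$\|g\|^2\le\eta\Lambda+C_\eta\sum_i\Big(\int G\varphi_i\Big)^2\quad\text{a.e. on }\Omega .$$
By Lemma \ref{lem:average}, $\int_E\|g\|^2\le C\eta+C_\eta|E|^{1-2/p_0}$ for all measurable $E\subset\Omega$. This is the uniform integrability.

Since $\eps\|g\|\to0$ in measure, it follows that $y\to0$ in $L^1$. Finally, Lemma \ref{lem:tails} gives $n\le\eta h+C_\eta y$ and $\|g-Pg\|^2\le C(y+n)$.
\end{proof}

We record three consequences. First, the measures \eqref{eq:cons} tend to $0$. Second, replacing $\zeta_R$ by a fixed $\zeta_L$ changes $(\rho_\eps,u_\eps,\theta_\eps)$ by at most $Ce^{-L^2/8}\|g\|$ when $R\ge L$. If $\mathcal S_k$ is the projection on spatial frequencies at most $k$, Lemma \ref{lem:average} therefore gives
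\begin{equation}\label{eq:xcomp}
\lim_{k\to\infty}\limsup_{\eps\to0}\|(1-\mathcal S_k)(\rho_\eps,u_\eps,\theta_\eps)\|_{L^2(\Omega)}=0 .
\end{equation}
Third, $G=2mg+\eps g^2$ on $\{Z<2\}$, while $|G-2mg|\le CmF/\eps$ on $\{Z\ge2\}$. Hence
\begin{equation}\label{eq:Gg}
\int\jap v^3\big|G-2mg-\eps g^2\one_{Z<2}\big|\,dv\le C\eps n .
\end{equation}
So the moments of order at most two of $G\zeta_R-2mg$ tend to $0$ in $L^1(\Omega)$. They are bounded by $C\|g\|$, so by uniform integrability they tend to $0$ in $L^2(\Omega)$. Writing $Pg=m\chi_\eps$, we have, coefficient by coefficient,
\begin{equation}\label{eq:chi}
2\chi_\eps=\rho_\eps+u_\eps\cdot v+\theta_\eps\frac{|v|^2-3}2+o(1)\quad\text{in }L^2(\Omega).
\end{equation}

We extract a subsequence along which $(\rho_\eps,u_\eps,\theta_\eps)\rightharpoonup(\rho,u,\theta)$ in $L^2(\Omega)$ and $q/\eps^2\rightharpoonup\hat q$ in $L^2(\Omega\times\R^6)$. Multiplying \eqref{eq:cons} by $\eps$ gives $\nabla_x\cdot u=0$ and $\nabla_x(\rho+\theta)=0$. Integrating \eqref{eq:cons} in $x$ shows that $\rho+\theta$ has mean zero. Thus $\rho=-\theta$, and both $G$ and $2mg$ converge weakly in $L^2$ to
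$$G_\infty=M\Big(u\cdot v+\theta\,\frac{|v|^2-5}2\Big).$$
Since $(f-M)/\eps=2mg+\eps g^2$, the bound \eqref{eq:Lambda} yields the convergence stated in Theorem \ref{thm:ns}.

\subsection{Identification of the fluxes}

Let $E_\eps=\{(t,x):\eps\|g\|\le c_0\}$. Its complement has measure $O(\eps^2)$. Define
$$\Psi_\eps=\Big(\frac{g-Pg}{\eps m}-\frac{\chi_\eps^2}2\Big)\one_{E_\eps}.$$
Lemma \ref{lem:relax} gives $\|\Psi_\eps\|_{\mathcal V}\le C(\sqrt d+\|g\|^2)$. A bounded and uniformly integrable family of Hilbert-valued functions is relatively weakly compact in $L^1$ \cite[Section IV.2]{DU}. We may therefore assume that $\Psi_\eps\rightharpoonup\Psi$ in $L^1(\Omega;\mathcal V)$.

\begin{lemma}\label{lem:flux}
Up to terms that tend to $0$ in $L^1(\Omega)$,
$$\mathsf A_\eps=u_\eps\otimes u_\eps-\tfrac13|u_\eps|^2I+2\int MA\Psi_\eps\,dv,\qquad\mathsf B_\eps=\tfrac52u_\eps\theta_\eps+2\int MB\Psi_\eps\,dv .$$
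Moreover, $\hat q=\ell\Psi$.
\end{lemma}

\begin{proof}
Let $\Phi$ be a component of $A$ or $B$, so that $P(m\Phi)=0$. By \eqref{eq:Gg}, \eqref{eq:t1} and Proposition \ref{prop:ui},
$$\frac1\eps\int\Phi G\zeta_R=\frac2\eps\int m\Phi\,(g-Pg)+\int M\Phi\chi_\eps^2+o(1)\quad\text{in }L^1(\Omega).$$
Outside $E_\eps$, both terms are bounded by $C\|g\|^2$, so they are negligible. On $E_\eps$, their sum is $2\int M\Phi\Psi_\eps+2\int M\Phi\chi_\eps^2$. We insert \eqref{eq:chi} and compute the Gaussian moments to get the two formulas.

Next, $\ell\chi_\eps=0$ implies $\sigma(\nabla-\nabla_*)\big(Pg\,(Pg)_*\big)=-\ell(\chi_\eps^2/2)$. So on $E_\eps$ identity \eqref{eq:defect} becomes
$$\frac q{\eps^2}=\ell\Psi_\eps+\sigma(\nabla-\nabla_*)\big(gg_*-Pg\,(Pg)_*\big).$$
The function under the derivative has norm at most $2\|g\|\|g-Pg\|$ in $L^2(\R^6)$, and this tends to $0$ in $L^1(\Omega)$. Multiply by $\one_{E_\eps}$ and pass to the limit against test functions supported in $\{v\ne v_*\}$. This gives $\hat q=\ell\Psi$.
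\end{proof}

\begin{lemma}\label{lem:visc}
The constants \eqref{eq:coef} are positive and finite, and $u,\theta\in L^2(0,T;H^1)$. With $\Sigma=\frac12(\nabla_xu+\nabla_xu^T)$, we have a.e. on $\Omega$
$$2\int MA\Psi=-2\nu\Sigma,\qquad2\int MB\Psi=-\tfrac52\kappa\nabla_x\theta,\qquad2\|\hat q\|_{L^2(\R^6)}^2=2\nu|\Sigma|^2+\tfrac52\kappa|\nabla_x\theta|^2 .$$
\end{lemma}

\begin{proof}
\textit{Step 1.} Let $\mathcal X$ be the closure of $\ell(C_c^\infty)$ in $L^2(\R^6)$. For $\psi\in C_c^\infty$, apply Lemma \ref{lem:relax} to $F=m(1+s\psi)$ and let $s\to0$. By \eqref{eq:defect}, we obtain $\|m\psi-P(m\psi)\|_-\le C\|\ell\psi\|_{L^2}$.

Let $\Phi=A:S+B\cdot e$, with $S$ symmetric and traceless and $e\in\R^3$. Since $P(m\Phi)=0$, we get $|\int M\Phi\psi|\le C\|\ell\psi\|_{L^2}$. So there is a unique $\Xi_\Phi\in\mathcal X$ with
$$\langle\Xi_\Phi,\ell\psi\rangle=\int M\Phi\psi\quad\text{for all }\psi\in C_c^\infty .$$
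The quadratic form $\|\Xi_\Phi\|_{L^2}^2$ is positive definite and invariant under $O(3)$. The variables $S$ and $e$ belong to inequivalent irreducible representations. By Schur's lemma and \eqref{eq:coef},
\begin{equation}\label{eq:schur}
2\|\Xi_\Phi\|_{L^2}^2=2\nu|S|^2+\tfrac52\kappa|e|^2 .
\end{equation}

\textit{Step 2.} We pass to the limit in \eqref{eq:G}. By \eqref{eq:J},
$$\int U\cdot\nabla\psi\,dv=2\iint\beta'(Z)FF_*\,\sigma\nabla\psi\cdot\frac q{\eps^2}.$$
The function $\beta'(Z)F$ is bounded by $2m$ and tends to $m$ locally in measure. By \eqref{eq:Lambda}, $\jap v(F-m)\to0$ in $L^2$. Hence $\beta'(Z)FF_*\sigma\nabla\psi\to mm_*\sigma\nabla\psi$ strongly in $L^2(\Omega\times\R^6)$. Since $\hat q$ is odd under the exchange of velocities, the limit of the display is $\langle\hat q,\ell\psi\rangle$. Also $v\cdot\nabla_xG_\infty=M(A:\Sigma+B\cdot\nabla_x\theta)$. Therefore
\begin{equation}\label{eq:limit}
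\langle\hat q,\ell\psi\rangle=-\int M\psi\,(A:\Sigma+B\cdot\nabla_x\theta)\,dv\quad\text{in }\mathcal D'(\Omega).
\end{equation}
Choosing finitely many $\psi$ that separate the independent components of $A$ and $B$, we see that $\Sigma$ and $\nabla_x\theta$ lie in $L^2(\Omega)$. Moreover $\int|\nabla_xu|^2dx=2\int|\Sigma|^2dx$. By separability, for a.e. $(t,x)$ identity \eqref{eq:limit} holds for all $\psi$.

\textit{Step 3.} Fix such a point, at which also $\Psi\in\mathcal V$ and $\ell\Psi=\hat q\in L^2$. We claim that there are $\psi_k\in C_c^\infty$ with $\psi_k\to\Psi$ in $\mathcal V$ and $\ell\psi_k\to\hat q$ in $L^2$. Let $[\psi]^2=\int M\,(a*M)\nabla\psi\cdot\nabla\psi$, so that $\|\ell\psi\|_{L^2}\le2[\psi]$. When $|\ell\Psi|^2$ is expanded, the cross term is integrable by \eqref{eq:K}. Hence $[\Psi]<\infty$.

The identity $a(v-v_*)v\cdot v=a(v-v_*)v_*\cdot v_*$ gives $(a*M)v\cdot v\le C\jap v^{\gamma+2}$. As $\zeta_L$ is radial,
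$$(a*M)\nabla\zeta_L\cdot\nabla\zeta_L\le C\jap v^{\gamma-2}\one_{|v|\ge L}.$$
So $\zeta_L\Psi\to\Psi$ both in $\mathcal V$ and for the seminorm $[\cdot]$. Mollification proves the claim.

Thus $\hat q\in\mathcal X$ and $\int M\Phi\Psi=\langle\Xi_\Phi,\hat q\rangle$. By \eqref{eq:limit}, $\hat q=-\Xi_{A:\Sigma+B\cdot\nabla_x\theta}$. The three identities now follow from \eqref{eq:schur} and polarization.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{thm:ns}]
\textit{Step 1: the equations.} Let $\vartheta_\eps=\frac35\theta_\eps-\frac25\rho_\eps$ and $\pi_\eps=\rho_\eps+\theta_\eps$. We decompose
$$u_\eps=\mathbb Pu_\eps+\nabla_x\phi_\eps,\qquad\theta_\eps=\vartheta_\eps+\tfrac25\pi_\eps .$$
By \eqref{eq:cons}, for each Fourier mode and in the sense of measures in time,
\begin{equation}\label{eq:slow}
\partial_t\mathbb Pu_\eps+\mathbb P\nabla_x\cdot\mathsf A_\eps=o(1),\qquad\partial_t\vartheta_\eps+\tfrac25\nabla_x\cdot\mathsf B_\eps=o(1).
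\end{equation}
The fluxes are bounded in $L^1(\Omega)$ by Lemma \ref{lem:flux}. Each mode of $(\mathbb Pu_\eps,\vartheta_\eps)$ is therefore bounded in $BV(0,T)$. With \eqref{eq:xcomp}, this gives $(\mathbb Pu_\eps,\vartheta_\eps)\to(u,\theta)$ strongly in $L^2(\Omega)$.

The acoustic part $(\nabla_x\phi_\eps,\pi_\eps)$ converges weakly to $0$. So do its products with the strongly convergent part. Its self-interactions do not contribute to \eqref{eq:slow}, by Lemma \ref{lem:acoustic}. With Lemmas \ref{lem:flux} and \ref{lem:visc}, the limit of \eqref{eq:slow} is \eqref{eq:nsf}. The initial data were identified after Lemma \ref{lem:cons}. Weak continuity in time follows from the equations and the bound in $L^\infty_tL^2_x$.

\textit{Step 2: the energy inequality.} As $Z\to1$, $\mathfrak h/w^2\to2$. For each $\eta>0$, the function $g\one_{|Z-1|\le\eta}$ has the same weak limit as $g$, namely $G_\infty/(2m)$. We have $2\|G_\infty/(2m)\|^2=\frac12(|u|^2+\frac52\theta^2)$. Integrate \eqref{eq:apriori} against a nonnegative function of time, and use weak lower semicontinuity and the last identity of Lemma \ref{lem:visc}. This gives \eqref{eq:energy} for a.e. $t$, hence for all $t$ by weak continuity.

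\textit{Step 3: well-prepared data.} The temperature satisfies an energy equality. Indeed, $u\cdot\nabla_x\theta\in L^1(\Omega)$. Let $j$ be smooth and convex, with $j'$ and $j''$ bounded. Mollify the equation in $x$, multiply by $j'$ of the mollified temperature, and remove the mollification. Since $\nabla_x\cdot u=0$, we get
$$\int j(\theta_t)+\kappa\int_0^t\!\!\int j''(\theta)|\nabla_x\theta|^2=\int j(\theta_0).$$
Take $j(0)=j'(0)=0$ and let $j''$ increase to $1$. Subtracting $\frac52$ times the resulting identity from \eqref{eq:energy} leaves Leray's inequality.
\end{proof}

\section{The Euler limit}\label{sec:euler}

\begin{proof}[Proof of Theorem \ref{thm:euler}]
We use the logarithm of the strong solution as a test function. We have $\ln(M/M^u)=\frac12\delta^2|u|^2-\delta u\cdot v$, which is affine in $v$, so \eqref{eq:local} applies to it. Let $\mathcal E(t)=\mathbf H(f_t|M_t^u)+\frac12\int\tr\mathfrak m_t$ and $\tilde v=v-\delta u$. The Euler equations give
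$$(\partial_t+\delta^{-1}v\cdot\nabla_x)\ln(M/M^u)=\delta\,\tilde v\cdot\nabla_xp-A(\tilde v):\nabla_xu .$$
Combining \eqref{eq:local} with the entropy inequality, we find for a.e. $t$
\begin{align*}
\mathcal E(t)+\frac1{\eps\delta}\int_0^t\!\!\int D(f)\le{}&\mathbf H(f_0|M_0^u)-\int_0^t\!\!\int\nabla_xu:\Big(\int A(\tilde v)f\,dv+\mathfrak m\Big)\\
&+\delta\int_0^t\!\!\iint f\,\tilde v\cdot\nabla_xp .
\end{align*}

In the notation of Section \ref{sec:est}, $\int Af=2\int mA\,(w-Pw)+\int Aw^2$. We apply Lemmas \ref{lem:relax} and \ref{lem:tails} to $f(t,x,\cdot+\delta u)$, which has the same entropy production as $f$. By Young's inequality,
$$|\nabla_xu|\,\Big|\int A(\tilde v)f\,dv\Big|\le C\big(\sqrt D+D^{3/4}+H(f|M^u)\big)\le\frac D{\eps\delta}+C\eps\delta+CH(f|M^u).$$
The term with $\mathfrak m$ is at most $C\int_0^t\mathcal E$. With $\rho_f=\int f\,dv$, the local conservation of mass turns the pressure term into
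$$\delta^2\Big[\int p\,(\rho_f-1)\Big]_0^t-\delta^2\int_0^t\!\!\int(\rho_f-1)(\partial_tp+u\cdot\nabla_xp).$$
Pinsker's inequality gives $\|\rho_f-1\|_{L^1}^2\le2\mathbf H(f|M^u)$. Using Young's inequality again, we arrive at
$$\mathcal E(t)\le C\big(\mathbf H(f_0|M_0^u)+\eps\delta+\delta^4\big)+C\int_0^t\mathcal E(s)\,ds .$$
The function $\mathcal E$ is essentially bounded, so Gronwall's lemma concludes the proof.
\end{proof}

\appendix
\section{Renormalization relative to the Maxwellian}\label{app:renorm}

We prove \eqref{eq:G}. Let $\varphi(t,x,v)\ge0$ be a test function and let $\beta_k$ be as in \eqref{eq:beta}. For a.e. $(t,x)$, the regularity noted in Section \ref{sec:est} allows us to integrate by parts in $v$. Using $f\beta_k''(f)\nabla f=\nabla(f\beta_k'(f)-\beta_k(f))$, we get
\begin{multline*}
-\int J\cdot\nabla\big(\varphi\beta_k'(f)\big)=\int\beta_k(f)\big(\bar a:\nabla^2\varphi+2\bar b\cdot\nabla\varphi\big)\\
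+\int\varphi\Big(\bar c\,\big(\beta_k(f)-f\beta_k'(f)\big)-\beta_k''(f)\,\bar a\nabla f\cdot\nabla f\Big).
\end{multline*}
Hence \eqref{eq:renorm}, with $\delta=\eps$, means that
\begin{equation}\label{eq:fluxform}
\eps\iiint\beta_k(f)\,(\eps\partial_t+v\cdot\nabla_x)\varphi\le\iiint J\cdot\nabla\big(\varphi\beta_k'(f)\big).
\end{equation}
Let $k$ range over a compact subset of $(0,\infty)$. By \eqref{eq:J}, both $\beta_k'(f)J$ and $\beta_k''(f)\nabla f\cdot J$ are bounded by
$$C\,\big(\tr\bar a+\one_{f\le C}\,\bar a\nabla f\cdot\nabla f\big)^{1/2}|q|_* .$$
This is locally integrable by Definition \ref{def:sol}. We may therefore replace $\varphi$ by $\varphi\,\omega(k/M)/M$ in \eqref{eq:fluxform} and integrate in $k$. Since
$$\int\beta_k(f)\,\omega\Big(\frac kM\Big)\frac{dk}M=M\beta(Z),\qquad\int\beta_k'(f)\,\omega\Big(\frac kM\Big)\frac{dk}M=\beta'(Z),$$
we obtain
$$\eps(\eps\partial_t+v\cdot\nabla_x)\big(M\beta(Z)\big)\ge\nabla\cdot(\beta'(Z)J)-\beta''(Z)\nabla Z\cdot J .$$
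A nonnegative distribution is a Radon measure. Dividing by $\eps^2$ gives \eqref{eq:G}.

\section{Acoustic oscillations}

The following argument is due to Lions and Masmoudi \cite{LM99}.

\begin{lemma}\label{lem:acoustic}
In the proof of Theorem \ref{thm:ns}, $\mathbb P\nabla_x\cdot(\nabla_x\phi_\eps\otimes\nabla_x\phi_\eps)\to0$ and $\nabla_x\cdot(\pi_\eps\nabla_x\phi_\eps)\to0$ against test functions in $C_c^\infty([0,T)\times\T^3)$.
\end{lemma}

\begin{proof}
By \eqref{eq:xcomp}, it suffices to treat $\phi=\mathcal S_k\phi_\eps$ and $\pi=\mathcal S_k\pi_\eps$ for fixed $k$. The functions $\nabla_x\phi$ and $\pi$ are uniformly bounded, smooth in $x$, and of bounded variation in $t$. By \eqref{eq:cons} and the $L^1$ bound on the fluxes,
$$\eps\partial_t\nabla_x\phi+\nabla_x\pi=O(\eps),\qquad\eps\partial_t\pi+\tfrac53\Delta_x\phi=O(\eps)$$
as measures. The product rule for functions of bounded variation gives
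\begin{align*}
\nabla_x\cdot(\nabla_x\phi\otimes\nabla_x\phi)&=\nabla_x\big(\tfrac12|\nabla_x\phi|^2-\tfrac3{10}\pi^2\big)-\tfrac35\,\eps\,\partial_t(\pi\nabla_x\phi)+O(\eps),\\
\nabla_x\cdot(\pi\nabla_x\phi)&=-\eps\,\partial_t\big(\tfrac12|\nabla_x\phi|^2+\tfrac3{10}\pi^2\big)+O(\eps).
\end{align*}
The gradient is removed by $\mathbb P$, and the other terms tend to $0$.
\end{proof}

\end{document}
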